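# The integral cohomology ring of a twisted character variety determines its degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The twisted character varieties of a surface of genus $g\ge2$, of rank $n$ and degrees $d$ prime to $n$, are Galois conjugate. Hausel asked whether they are homeomorphic. We prove, for all $g$ and $n$ and for each of $GL_n$, $SL_n$ and $PGL_n$, that two of them are homeomorphic only when $d'\equiv\pm d \pmod n$. For $GL_n$ and $SL_n$ the integral cohomology ring already distinguishes them. This proves a conjecture of Shen and Zhang. For $GL_n$ we also determine the subrings of $\mathbb Q$ over which the cohomology rings become isomorphic.

## 1. Introduction

Fix $g\ge2$ and $n\ge1$. For $d$ prime to $n$, let
$$M_d=\Big\{(A_i,B_i)\in GL_n(\mathbb C)^{2g}:\ \prod_{i=1}^g[A_i,B_i]=e^{2\pi\sqrt{-1}\,d/n}\Big\}\Big/PGL_n(\mathbb C).$$
Let $\check M_d\subset M_d$ be the subvariety where all the matrices lie in $SL_n$. The $PGL_n$ character variety is $\hat M_d=\check M_d/\Gamma$, where $\Gamma=\mu_n^{2g}$ acts by scaling the matrices.

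As $d$ varies these varieties are Galois conjugate, and Hausel [H, Problem 3.12] asked whether they are homeomorphic. Their rational cohomology rings are isomorphic for $GL_n$ [dCMSZ], and so are their homotopy groups [SZ].

The best previous result is due to Shen and Zhang [SZ]. They conjectured that $H^*(M_d;\mathbb Z)\cong H^*(M_{d'};\mathbb Z)$ as graded rings if and only if $d'\equiv\pm d\pmod n$ [SZ, Conjecture 0.4]. They reduced this to a condition on automorphisms of the rational cohomology ring, and showed that this ring has a unique relation of lowest degree. By a large linear algebra computation they proved the conjecture for $(g,n)=(2,5)$. To my knowledge no other nontrivial case was known.

**Theorem A.** *Let $g\ge2$, and let $d,d'$ be prime to $n$. For $X=M$ or $X=\check M$, the following are equivalent:*

1. *$d'\equiv\pm d\pmod n$;*
2. *$X_d$ and $X_{d'}$ are isomorphic varieties;*
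3. *they are homeomorphic;*
4. *they are homotopy equivalent;*
5. *$H^*(X_d;\mathbb Z)\cong H^*(X_{d'};\mathbb Z)$ as graded rings.*

*For $X=\hat M$, conditions 1–3 are equivalent.*

So for $n\ge3$ the conjugates of $M_1$ realize exactly $\varphi(n)/2$ homotopy types.

**Theorem B.** *Let $R$ be a subring of $\mathbb Q$. The graded rings $H^*(M_d;R)$ and $H^*(M_{d'};R)$ are isomorphic if and only if $d'\equiv ud \pmod{nR}$ for some $u\in R^\times$.*

In particular the rings are isomorphic over $\mathbb Z_{(p)}$ for every prime $p$. For $n=5$ and $(d,d')=(1,2)$, they are isomorphic over $\mathbb Z[1/p]$ exactly when $p\not\equiv\pm1\pmod 5$.

**Method.** We start from the method of Scaduto and Stoffregen [SS] for rank two bundles. They pass between integral Chern classes and canonical rational classes by formally twisting with $\det^{-1/2}$, and they read off divisibility from explicit symmetric functions. The simplest trace of this twist is the congruence $\alpha^2\equiv\beta\pmod 4$ between Newstead's classes.

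In rank $n$, twisting with $\det^{-1/n}$ gives congruences in which $d^2$ and $d^3$ appear (§5). They determine $\pm d$, provided that every ring isomorphism preserves the classes involved up to scalars. Following the strategy of [SZ], we deduce this from the first relation. There are two main new steps, both valid for all $g$:

- a closed formula for the first relation modulo odd classes (§3);
- a rigidity theorem for that formula, proved by studying its critical locus (§4).

## 2. Tautological classes

The map $(A_1,B_1,\dots,A_g,B_g)\mapsto(B_g,A_g,\dots,B_1,A_1)$ inverts the product of commutators. This gives $1\Rightarrow2$ in Theorem A, and $2\Rightarrow3\Rightarrow4\Rightarrow5$ is clear. If $n\le4$ or $n=6$, every unit modulo $n$ is $\pm1$, and both theorems follow.

**From now on $n\ge5$ and $n\ne6$.** Put $N=(n-1)(2g-1)$. Then
$$n<N-1,\qquad 2N\le 8(g-1)(n-2)\le(g-1)n^2. \tag{2.1}$$

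Let $C$ be a curve of genus $g$, with base point $o$, point class $\omega$, and symplectic basis $e_j$ of $H^1(C;\mathbb Z)$. For a rank $n$ bundle $V$, the Chern classes of $V\otimes(\det V)^{-1/n}$ are defined by the twisting formula
$$\bar c_k(V)=\sum_{j=0}^k\binom{n-j}{k-j}\Big(-\frac{c_1(V)}n\Big)^{k-j}c_j(V). \tag{2.2}$$
They are rational characteristic classes of $\mathbb P(V)$. For a bundle on $C\times W$ and $2\le k\le n$, write
$$\bar c_k(V)=a_k+\sum_j e_j\psi_{kj}+\omega f_k .$$
The classes $a_k,\psi_{kj},f_k$ on $W$ have degrees $2k$, $2k-1$, $2k-2$. Let $\mathcal A$ be the free graded-commutative $\mathbb Q$-algebra on these symbols. It is the rational cohomology of each component of $\operatorname{Map}(C,BPGL_n)$, by Thom's theorem (see [AB, §2]).

We use the following known facts.

**(a)** $M_d$ is diffeomorphic to the moduli space of stable Higgs bundles of rank $n$ and degree $d$. There is a universal bundle $E$ on $C\times M_d$, and $\mathbb P(E)$ is topologically the tautological family of flat projective bundles [HT, §5].

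**(b)** The determinant $M_d\to(\mathbb C^*)^{2g}$ is a fibre bundle with simply connected fibre $\check M_d$ [BGG, DU]. Moreover
$$H^*(M_d;\mathbb Q)=H^*((\mathbb C^*)^{2g};\mathbb Q)\otimes H^*(\hat M_d;\mathbb Q).$$

**(c)** The map $\mathcal A\to H^*(\hat M_d;\mathbb Q)$ defined by $E$ is surjective [M1].

**(d)** An element of $\Gamma$ of order $m>1$ has fixed locus of complex codimension $(2g-2)n^2(1-1/m)\ge(g-1)n^2$ in $\check M_d$. Identify $\Gamma$ with its dual by the Weil pairing. The corresponding isotypic part of $H^*(\check M_d;\mathbb C)$ vanishes in degrees below this codimension [MS, Theorem 0.3 and Remark 0.6]. Hence $H^i(\check M_d;\mathbb Q)=H^i(\hat M_d;\mathbb Q)$ for $i<2N$.

The next lemma is in [SZ, §0.4]. We include the short derivation.

**Lemma 2.1.** *The kernel of $\mathcal A\to H^*(\hat M_d;\mathbb Q)$ is zero in degrees below $2N-2$, and one-dimensional in degree $2N-2$.*

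*Proof.* Put
$$J_{h,l}=\frac{(1+q^ht^{2l+1})^{2g}}{(1-q^ht^{2l})(1-q^ht^{2l+2})}.$$
By the formula conjectured in [HRV] and proved in [Sch, Me], the Poincaré polynomial of $M_d$ is the value at $q=1$ of
$$(qt^2)^{(g-1)n^2}(1-q)(1-qt^2)\,[T^n]\operatorname{Log}\sum_\lambda T^{|\lambda|}(qt^2)^{(1-g)\sum_i(\lambda_i')^2}\prod_{\square\in\lambda}J_{h(\square),l(\square)}.$$
Here $h$, $l$ and $\lambda_i'$ are hook, leg and column lengths, and Log is the plethystic logarithm in $q,-t,T$.

Expand Log. Apart from the terms $(1^n)$, $(2,1^{n-2})$ and the product $(1^{n-1})\cdot(1)$, every term has $t$-order at least $8(g-1)(n-2)\ge2N$. After division by $(1+qt)^{2g}$, those three terms give
$$\prod_{k=2}^nJ_{k,k-1}+(qt^2)^{2(g-1)(n-1)}\,(J_{n,n-2}-J_{n-1,n-2})\prod_{k=1}^{n-2}J_{k,k-1}.$$
At $q=1$ the first summand is the Poincaré series of $\mathcal A$, and the second is $-t^{2N-2}+O(t^{2N-1})$. Now use (c). ∎

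Let
$$S=\mathcal A/(\psi_{kj})=\mathbb Q[a_2,\dots,a_n,f_2,\dots,f_n].$$
We grade $S$ by *weight*, meaning half the cohomological degree. Thus $a_k$ has weight $k$ and $f_k$ has weight $k-1$. Put
$$\chi(z)=z^n+a_2z^{n-2}+\dots+a_n,\qquad \eta(z)=f_2z^{n-2}+\dots+f_n .$$

**Test families.** Let $\mathcal T=(\mathbb{CP}^\infty)^n$, with line bundles $L_i$ and $x_i=c_1(L_i)$. For $\ell\in\mathbb Z^n$ with $\sum\ell_i=d$, let
$$V_\ell=\bigoplus_i\mathcal O(\ell_io)\boxtimes L_i\quad\text{on } C\times \mathcal T.$$
It defines a homomorphism $\operatorname{ev}_\ell:S\to\mathbb Q[x_1,\dots,x_n]$, given by
$$\chi+\omega\eta\longmapsto\prod_i(z+\bar x_i+\bar\ell_i\omega),$$
where a bar denotes subtraction of the mean. The map $(\bar x,\bar\ell)\mapsto(\chi,\eta)$ is dominant, and the vectors $\bar\ell$ are Zariski dense in the sum-zero hyperplane. So the maps $\operatorname{ev}_\ell$ are jointly injective.

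## 3. The first relation

Let $z_1,\dots,z_n$ be the roots of $\chi$. Define
$$\rho=\sum_{i=1}^n\chi'(z_i)^{2g-1}=\frac1{2\pi\sqrt{-1}}\oint\frac{\chi'(z)^{2g}}{\chi(z)}\,dz,\qquad F=d\rho_\chi(\eta)=\sum_{k=2}^nf_k\frac{\partial\rho}{\partial a_k},$$
where the contour encloses all the roots. The polynomial $\rho\in\mathbb Q[a_2,\dots,a_n]$ has weight $N$. It is nonzero at any $\chi$ with exactly one simple root. So $F$ is a nonzero element of $S$ of weight $N-1$.

**Theorem 3.1.** *The relation in degree $2N-2$ maps to a nonzero multiple of $F$ in $S$.*

*Proof.* We use the fact that the representations have no invariant line, as in Weitsman's proof of Newstead's conjecture [W]. Letting the puncture move lowers the degree of the resulting relation by two.

*Construction.* Put $G=PGL_n(\mathbb C)$ and $\mathbb P=\mathbb P^{n-1}$. Let $B$ be a second copy of $C$, and choose a fixed-point-free orientation-reversing involution $\iota$ of $C$. For $b\in B$, the group $\pi_b=\pi_1(C\setminus b,\iota b)$ is free of rank $2g$. Let $\mathcal H\to B$ be the bundle with fibre $\operatorname{Hom}(\pi_b,G)\cong G^{2g}$, and put $\mathcal Y=EG\times_G\mathcal H$.

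The tautological flat family maps $\mathcal Y$ to the fibrewise mapping space with fibres $\operatorname{Map}(C\setminus b,BG)$. On each fibre this is the standard weak equivalence
$$EG\times_GG^{2g}\simeq\operatorname{Map}\Big(\bigvee\nolimits^{2g}S^1,BG\Big).$$
Consequently, for a CW complex $W$, a $G$-bundle on $((B\times C)\setminus\Delta)\times W$ determines a map $B\times W\to\mathcal Y$ over $B$, naturally and uniquely up to homotopy. If the bundle has a family of flat connections along the punctured curves, this map is given by holonomy.

Let $\mathcal Z\subset\mathcal H\times\mathbb P$ consist of the pairs $(\phi,\lambda)$ such that $\phi$ fixes $\lambda$. It is a closed $G$-invariant submanifold. Its normal bundle is complex, of rank $2g(n-1)$, with fibre the space of cocycles $Z^1(\pi_b,T_\lambda\mathbb P)$. Integrating the equivariant Thom class of $\mathcal Z$ over $\mathbb P$ gives
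$$\kappa\in H^{2N}(\mathcal Y;\mathbb Q).$$
This class restricts to zero on the open set of representations without a fixed point in $\mathbb P$.

Pull $\kappa$ back to $B\times\operatorname{Map}_d(C,BG)$ and integrate over $B$. We obtain an element $\Upsilon\in\mathcal A$ of degree $2N-2$. A point of $M_d$ has no invariant line, since such a line would force $e^{2\pi\sqrt{-1}d/n}=1$. By (a), $\Upsilon$ vanishes on $M_d$. So it is a relation, and it remains to compute $\operatorname{ev}_\ell(\Upsilon)$.

*A flat model for $V_\ell$.* Let $D=\mathcal O(B\times o-\Delta)$ on $B\times C$. Off the diagonal it is isomorphic to the pullback of $\mathcal O(o)$. It has degree zero on each $b\times C$, so it carries a smooth family of flat connections along $C$. We may therefore compute with the flat family $\bigoplus_iD^{\ell_i}\otimes L_i$ in place of $V_\ell$.

Let $D_o,D_\Delta,D_\iota$ be the restrictions of $D$ to the sections $b\mapsto o$, $b\mapsto b$, $b\mapsto\iota b$. Their degrees on $B$ are
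$$-1,\qquad 2g-1,\qquad -1 .$$

Let $\mathcal N_k$ be the rank $2g$ bundle on $B$ with fibre
$$Z^1(\pi_b,D^k)=H^1(C\setminus b,\iota b;D^k).$$
The other cohomology groups of this pair vanish. We compute the class of $\mathcal N_k$ in $K^0(B)$ by additivity of the index. A fixed cell decomposition of $C$ shows that $H^*(C;D^k)$ has index $(2-2g)[D_o^k]$. The local cohomology $H^*(C,C\setminus b;D^k)$ is $D_\Delta^k$ in degree two. The cohomology of the point $\iota b$ is $D_\iota^k$. Hence
$$[\mathcal N_k]=(2g-2)[D_o^k]+[D_\Delta^k]+[D_\iota^k].$$
Its degree is $k\big(-(2g-2)+(2g-1)-1\big)=0$.

*Localization.* The pulled-back $\mathbb P$-bundle on $B\times\mathcal T$ is $\mathbb P(\bigoplus_i D_\iota^{\ell_i}\otimes L_i)$. Its $n$ coordinate sections map into $\mathcal Z$. Along the $i$-th section, the normal bundle of $\mathcal Z$ pulls back to
$$\bigoplus_{j\ne i}\mathcal N_{\ell_j-\ell_i}\otimes L_jL_i^{-1},$$
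whose Euler class is $\prod_{j\ne i}(x_j-x_i)^{2g}$. The localization formula for a split projective bundle now gives
$$\kappa|_{B\times\mathcal T}=\sum_i\prod_{j\ne i}\frac{(x_j-x_i)^{2g}}{x_j-x_i-(\ell_j-\ell_i)\omega_B}.$$
The coefficient of $\omega_B$ is
$$\frac1{2g-1}\Big(\sum_k\ell_k\frac{\partial}{\partial x_k}\Big)\sum_i\prod_{j\ne i}(x_j-x_i)^{2g-1}=\frac{\operatorname{ev}_\ell(F)}{2g-1}.$$
So $\Upsilon$ maps to $F/(2g-1)$ in $S$. In particular $\Upsilon\ne0$, and it spans the relations of degree $2N-2$ by Lemma 2.1. ∎

For a space $X$, let $\bar H(X)$ be the quotient of $H^*(X;\mathbb Q)$ by the ideal generated by all classes of odd degree. By (b), (d), Lemma 2.1 and Theorem 3.1, each of $\bar H(M_d)$, $\bar H(\check M_d)$ and $\bar H(\hat M_d)$ equals $S/(F)$ in weights at most $N-1$. The generators of $S$ have weight less than $N-1$. We conclude:

**Corollary 3.2.** *Let $X$ be $M$, $\check M$ or $\hat M$. Every graded ring isomorphism $H^*(X_{d'};\mathbb Q)\to H^*(X_d;\mathbb Q)$ induces a graded automorphism $\Phi$ of $S$ with $\Phi(F)\in\mathbb QF$.*

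## 4. Rigidity

**Theorem 4.1.** *Every graded automorphism of $S\otimes\mathbb C$ that preserves the line $\mathbb CF$ also preserves the lines $\mathbb Ca_2$ and $\mathbb Ca_3$.*

Write $\operatorname{Spec}(S\otimes\mathbb C)=\mathfrak c\times\mathcal P$. Here $\mathfrak c$ is the space of monic polynomials $\chi$ of degree $n$ whose roots sum to zero, and $\mathcal P$ is the space of polynomials $\eta$ of degree at most $n-2$. The critical locus of $F$ is
$$\operatorname{Crit}F=\{(\chi,\eta):\ d\rho_\chi=0,\ \eta\in\ker\operatorname{Hess}_\chi\rho\}.$$

**Lemma 4.2.**

1. *A critical point of $\rho$ that has a multiple root has no simple root.*
2. *The squarefree critical points of $\rho$ form a set of dimension at most one.*
3. *Suppose every root of $\chi$ is double or triple. Then $\chi$ is critical. If $g\ge3$, the Hessian vanishes at $\chi$. If $g=2$, the quadratic term of $\rho(\chi+\eta)$ is $\sum_y c_y\,\eta(y)^2$, summed over the distinct roots $y$. Writing $\chi=(z-y)^\mu v$ with $v(y)\ne0$, we have $c_y=81v(y)$ for $\mu=3$ and $c_y=48v'(y)$ for $\mu=2$.*

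*Proof.* As a function of the roots, $\rho$ is translation invariant. So all $\partial\rho/\partial z_k$ vanish at a critical point. For $j\ge0$, the vector field $\sum_kz_k^{j+1}\partial/\partial z_k$ sends $\chi'(z_i)=\prod_{k\ne i}(z_i-z_k)$ to $\chi'(z_i)\,q_j(z_i)$, where
$$q_j(z)=(n-1-j)z^j+\sum_{s=1}^j\Big(\sum_kz_k^s\Big)z^{j-s}.$$
The polynomials $q_0,\dots,q_{n-2}$ form a basis of $\mathcal P$. Hence at a critical point
$$\sum_i\chi'(z_i)^{2g-1}q(z_i)=0\quad\text{for all }q\in\mathcal P. \tag{4.1}$$

(1) Only simple roots contribute to (4.1), and there are at most $n-2$ of them. If one exists, choose $q$ nonzero there and zero at the others. This contradicts (4.1).

(2) For distinct roots, the only linear relation among the values $q(z_i)$, for $q\in\mathcal P$, is $\sum_i q(z_i)/\chi'(z_i)=0$. So $\chi'(z_i)^{2g}$ is independent of $i$. The vector of residues of $dz/\chi$ therefore lies in a fixed finite union of lines.

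It suffices to show that the locally defined map from $\chi$ to this vector is an immersion. If $\eta\in\mathcal P$ is in the kernel of its differential, then $\eta/\chi^2$ has no residues. So $\eta/\chi^2=(s/\chi)'$ for a polynomial $s$ with $\deg s<n$. If $s\neq0$, then $\eta=s'\chi-s\chi'$ has degree $\deg s+n-1>n-2$. Hence $\eta=0$.

(3) Expand $(\chi'+\eta')^{2g}/(\chi+\eta)$ in $\eta$. The linear term is
$$2g\,\frac{\chi'^{2g-1}\eta'}{\chi}-\frac{\chi'^{2g}\eta}{\chi^2}.$$
It is regular at a root of multiplicity $\mu\ge2$, because $2g(\mu-1)\ge2\mu$. The quadratic term is
$$\frac{\chi'^{2g}\eta^2}{\chi^3}-2g\,\frac{\chi'^{2g-1}\eta\eta'}{\chi^2}+\binom{2g}2\frac{\chi'^{2g-2}\eta'^2}{\chi}.$$
Its summands have orders at least $m$, $m+1$, $m+2$ at the root, where $m=2g(\mu-1)-3\mu$. For $g\ge3$ there are no poles. For $g=2$ and $\mu=3$ the residue is $81v\eta^2$, evaluated at $y$. For $g=2$ and $\mu=2$, the first two summands have residues $48v'\eta^2+32v\eta\eta'$ and $-32v\eta\eta'$. ∎

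*Proof of Theorem 4.1.* Let $\mathbf G$ be the linear algebraic group of graded automorphisms preserving $\mathbb CF$, and let $\mathbf G^\circ$ be its identity component. Put $\varepsilon=1$ if $g=2$, and $\varepsilon=0$ otherwise. Put
$$(p,q)=(n-2,2)\ \text{ for $n$ odd},\qquad (p,q)=(n-3,3)\ \text{ for $n$ even}.$$
Then $p$ is odd and $p>q$.

For odd $k$ with $3\le k\le p$, let $Y_k\subset\mathfrak c\times\mathcal P$ be the set of pairs
$$\chi=(z-y)^kP^3Q^2,\qquad \eta=\big((z-y)^{k-2}PQ\big)^{\varepsilon}s. \tag{4.2}$$
Here $P$ and $Q$ are monic, with $\deg P=0$ for $n$ odd and $\deg P=1$ for $n$ even. The polynomial $s$ is arbitrary subject to $\deg\eta\le n-2$.

The parameters $(y,P,Q,s)$ form an affine space $\tilde Y_k$, since $\chi\in\mathfrak c$ is one linear condition. When $k=3$, we use the single polynomial $(z-y)P$ as a parameter in place of $(y,P)$. The map $\tilde Y_k\to\mathfrak c\times\mathcal P$ is finite and generically injective. So $Y_k$ is closed and irreducible, with normalization $\tilde Y_k$.

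*Step 1: $Y_3$ is $\mathbf G^\circ$-invariant.* The projection $Z$ of $Y_3$ to $\mathfrak c$ has positive dimension. Let $\chi$ be a general point of $Z$. By Lemma 4.2(2), it is not in the closure of the squarefree critical points. A double or triple root cannot split without creating a simple root. So by Lemma 4.2(1) and (3), the critical set of $\rho$ coincides with $Z$ near $\chi$.

If $g\ge3$, the kernel of the Hessian at $\chi$ is all of $\mathcal P$. If $g=2$, every $c_y$ is nonzero. Indeed, if $\mu_{y'}$ denotes the multiplicity of $y'$, then
$$\frac{v'(y)}{v(y)}=\sum_{y'\ne y}\frac{\mu_{y'}}{y-y'}$$
is nonzero for general $\chi$. Evaluations at the distinct roots are linearly independent on $\mathcal P$. So the kernel consists of the $\eta$ that vanish at all the roots.

In both cases $\operatorname{Crit}F$ coincides with $Y_3$ over a neighbourhood of $\chi$. Thus $Y_3$ is an irreducible component of $\operatorname{Crit}F$, and the connected group $\mathbf G^\circ$ preserves it.

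*Step 2: if $Y_k$ is invariant and $k<p$, then $Y_{k+2}$ is invariant.* The action lifts to the normalization $\tilde Y_k$. It preserves each irreducible component of the *ramification locus*, where $\tilde Y_k\to\mathfrak c\times\mathcal P$ is not an immersion.

Write (4.2) as $\chi=\prod P_j^{\mu_j}$ and $\eta=s\prod P_j^{\nu_j}$, with the $\mu_j$ distinct. Order the factors so that $\mu_1=k$ and $P_2=Q$. A tangent vector is killed by the differential exactly when
$$\sum_j\mu_j\frac{\dot P_j}{P_j}=0,\qquad \dot s=-s\sum_j\nu_j\frac{\dot P_j}{P_j}.$$

Work on the open set where the $P_j$ are squarefree and pairwise coprime, except that $P_1$ and $Q$ may share one root $y$. By partial fractions, the first equation has a nonzero solution exactly when this shared root exists. The solutions are then
$$\frac{\dot P_1}{P_1}=\frac{c}{k(z-y)},\qquad \frac{\dot Q}{Q}=-\frac{c}{2(z-y)},$$
with any other $\dot P_j$ equal to zero. The second equation becomes
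$$\dot s=-c\,\varepsilon\,\frac{k-4}{2k}\cdot\frac{s}{z-y}.$$
Since $k\ne4$, it is solvable with $c\neq0$ exactly when $\varepsilon s(y)=0$.

So one component of the ramification locus is given by $Q=(z-y)Q_1$ and $s=(z-y)^\varepsilon s_1$, with $y$ a root of $P_1$. Its image is $Y_{k+2}$, which is therefore invariant.

*Step 3: each $h\in\mathbf G^\circ$ satisfies $h(a_2)=c^2a_2$ and $h(a_3)=c^3a_3$ for some $c\in\mathbb C^*$.* By Steps 1 and 2, $Y_p$ is invariant. Its normalization is given by
$$\chi=(z-qt)^p(z+pt)^q,\qquad \eta=\big((z-qt)^{p-2}(z+pt)\big)^\varepsilon(s_0z^r+\dots+s_r),$$
where $r=n-2-\varepsilon(p-1)\ge1$. Here $t$ has weight $1$ and $s_i$ has weight $i+1$. We have
$$a_2=-\tfrac12pqn\,t^2,\qquad a_3=\tfrac13pqn(p-q)\,t^3,$$
and both coefficients are nonzero.

The formula for $a_2$ shows that the ramification locus lies in $\{t=0\}$. It contains the line $t=s_1=\dots=s_r=0$. Indeed, on this line $\partial\chi/\partial t=0$, and $\partial\eta/\partial t$ can be cancelled by varying $s_1$. So the functions of weight one that vanish on the ramification locus are exactly the multiples of $t$.

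The lift of $h$ is graded, by uniqueness of lifts to the normalization. Hence it sends $t$ to $ct$ for some $c$. Therefore $h(a_k)-c^ka_k$ vanishes on $Y_p$ for $k=2,3$.

It remains to show that restriction to $Y_p$ is injective in weights $2$ and $3$. Bases of these weight spaces are
$$a_2,\ f_3,\ f_2^2\qquad\text{and}\qquad a_3,\ a_2f_2,\ f_4,\ f_2f_3,\ f_2^3 .$$
If $r\ge2$, then $t,f_2,f_3,f_4$ are algebraically independent on $\tilde Y_p$, and injectivity follows. If $r=1$, then $g=2$ and $n$ is odd. In that case $t,f_2,f_3$ are algebraically independent, and
$$f_4=(6-n)\,tf_3+(\text{constant})\,t^2f_2 .$$
Injectivity follows because $n\ne6$.

*Step 4: the whole group.* Let $\Phi\in\mathbf G$. For $\lambda\in\mathbb C^*$, let $\tau_\lambda\in\mathbf G^\circ$ fix the $a_k$ and multiply the $f_k$ by $\lambda$. Apply Step 3 to $\Phi^{-1}\tau_\lambda\Phi$. It shows that $\Phi(a_2)$ and $\Phi(a_3)$ are homogeneous in the variables $f_k$, of degrees $j_2$ and $j_3$ satisfying $3j_2=2j_3$.

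Since $a_2$ has weight two, $j_2$ is $0$ or $2$. If $j_2=2$, then $\Phi(a_2)\in\mathbb Cf_2^2=\Phi(\mathbb Cf_2^2)$, contradicting injectivity. So $j_2=j_3=0$, which proves the theorem. ∎

## 5. Congruences, and the proof of Theorem A

Let $X=M$ or $\check M$. Let $\Lambda_d\subset S$ be the image of the integral cohomology of $X_d$ in $\bar H(X_d)$, in weights at most $3$. It is a graded lattice, closed under products of total weight at most $3$. It contains $c_k:=c_k(E|_{o\times X_d})$ for $k\le 3$.

Modulo odd classes of $X_d$ we have $c_1(E)=c_1+d\omega$. Formula (2.2) gives
$$
\begin{aligned}
\alpha:=nf_2&=n\int_Cc_2(E)-(n-1)d\,c_1,\\
2n\,a_2&=2n\,c_2-(n-1)c_1^2,\\
3n^2a_3&=3n^2c_3-3n(n-2)c_1c_2+(n-1)(n-2)c_1^3 .
\end{aligned}
\tag{5.1}
$$
Define $\beta_2$ and $\beta_3$ by dividing each of the last two right-hand sides by the greatest common divisor of its coefficients. Then $\beta_k\in\Lambda_d$, and $\beta_k$ is a rational multiple of $a_k$ by a factor depending only on $n$.

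Put $n'=n/2$ if $n\equiv2\pmod4$, and $n'=n$ otherwise.

**Lemma 5.1.** *The classes $\alpha,\beta_2,\beta_3$ are primitive in $\Lambda_d$. There are integers $m_2,m_3$, depending only on $n$, such that*
$$d^k\beta_k\equiv m_k\alpha^k\pmod{n'\Lambda_d},\qquad k=2,3. \tag{5.2}$$

*Proof.* We claim that every coefficient of $\beta_k$, other than the coefficient $m_k$ of $c_1^k$, is divisible by $n'$. For $k=2$ this holds because the common divisor is $\gcd(2,n-1)$.

For $k=3$, no odd prime dividing $n$ divides $(n-1)(n-2)$. If $4\mid n$, then $(n-1)(n-2)$ is exactly divisible by $2$, while the other two coefficients are divisible by $2n$. This proves the claim.

Thus $\beta_k\equiv m_kc_1^k$ modulo $n'$. Also $\alpha\equiv dc_1$ modulo $n$, by (5.1). This gives (5.2).

For primitivity we use the test families. In the affine space of holomorphic structures on a bundle of rank $n$ and degree $d$, the non-stable structures form strata of real codimension at least $2(n-1)(g-1)+2\ge10$ [AB, §7]. By transversality the stable locus is $5$-connected [DU].

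Hence, over the $6$-skeleton $\mathcal T^{(6)}$, the bundle $V_\ell$ admits a continuous family of stable holomorphic structures. With zero Higgs field, this gives a map $\mathcal T^{(6)}\to M_d$ pulling $\mathbb P(E)$ back to $\mathbb P(V_\ell)$. Since $\mathcal T^{(6)}$ is simply connected, (b) lets us homotope this map into $\check M_d$. Therefore
$$\operatorname{ev}_\ell(\Lambda_d)\subset\mathbb Z[x_1,\dots,x_n].$$

Now $\operatorname{ev}_\ell(\beta_k)$ is a polynomial in the elementary symmetric functions whose coefficients have no common factor. These functions are algebraically independent modulo every prime, so $\operatorname{ev}_\ell(\beta_k)$ is primitive. Finally,
$$\operatorname{ev}_\ell(\alpha)=\sum_i(d-n\ell_i)x_i,$$
which is primitive when $\ell_1=0$ and $\ell_2=1$. ∎

**Proposition 5.2.** *Let $R\subset\mathbb Q$ be a subring. Suppose a graded automorphism $\Phi$ of $S$ preserves $\mathbb QF$ and maps $\Lambda_{d'}\otimes R$ onto $\Lambda_d\otimes R$. Then $d'\equiv ud\pmod{nR}$ for some $u\in R^\times$.*

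*Proof.* The weight one part of $S$ is $\mathbb Q\alpha$, so $\Phi(\alpha)=\lambda_1\alpha$. By Theorem 4.1, $\Phi(\beta_k)=\lambda_k\beta_k$ for $k=2,3$. These three classes are primitive in both lattices, so each $\lambda_i$ lies in $R^\times$.

Apply $\Phi$ to (5.2) for $d'$, and compare with (5.2) for $d$:
$$d'^k\lambda_k\beta_k\equiv\lambda_1^km_k\alpha^k\equiv\lambda_1^kd^k\beta_k\pmod{n'\Lambda_d\otimes R}.$$
Since $\beta_k$ is primitive, $d'^k\lambda_k\equiv\lambda_1^kd^k\pmod{n'R}$. All the factors are units modulo $n'R$. Dividing the case $k=3$ by the case $k=2$ gives
$$d'\equiv ud\pmod{n'R},\qquad u=\lambda_1\lambda_2\lambda_3^{-1}.$$
If $n=2n'$, then $n'$ is odd. The congruence also holds modulo $2R$, because $R/2R$ has only one unit. ∎

Corollary 3.2 and Proposition 5.2 prove the "only if" part of Theorem B. With $R=\mathbb Z$, they prove $5\Rightarrow1$ in Theorem A for $M$ and $\check M$.

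**The case of $PGL_n$.** Let $h:\hat M_d\to\hat M_{d'}$ be a homeomorphism. Let $\Sigma$ and $\Sigma'$ be the images of the loci where $\Gamma$ does not act freely. By (d), they have real codimension at least $50$. Put
$$U=\hat M_d\setminus(\Sigma\cup h^{-1}\Sigma'),$$
and let $\check U\subset\check M_d$ be its preimage.

The closed set $K=\check M_d\setminus\check U$ is the union of the non-free locus and a finite cover of an open subset of $\Sigma'$. So $H_c^j(K;\mathbb Z)=0$ for $j>\dim_{\mathbb R}\check M_d-50$. By Alexander duality, $H_i(\check M_d,\check U;\mathbb Z)=0$ for $i<50$.

In particular $\check U$ is connected and $H_1(\check U;\mathbb Z)=0$. Since $\Gamma$ is abelian, $\check U$ is the maximal abelian cover of $U$. The same holds for the preimage $\check U'$ of $h(U)$ in $\check M_{d'}$. So $h$ lifts to a homeomorphism $\check U\to\check U'$.

In degrees at most $6$, the spaces $\check U$ and $\check U'$ have the same integral cohomology as $\check M_d$ and $\check M_{d'}$. Hence the automorphism $\Phi$ induced by $h$ in Corollary 3.2 matches the lattices of $\check M_{d'}$ and $\check M_d$. Proposition 5.2 gives $d'\equiv\pm d\pmod n$. This completes the proof of Theorem A. ∎

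## 6. The converse in Theorem B

We now work in the full cohomology rings. Primes denote objects on $M_{d'}$, and $c_1=c_1(E|_{o\times M_d})$ as before. We use two more known results.

**(e)** $H^*(M_d;\mathbb Z)$ is torsion-free [GS, Theorem 6.1]. It is generated by the Chern classes of the Künneth factors of $E$ in topological $K$-theory [M2, Theorem 3]. For a factor in $K^1$, the Chern classes are defined by suspension, and are fixed multiples of the components of the Chern character.

**(f)** For $u\in\mathbb Q^\times$, let $\sigma$ be the ring automorphism of $H^*(C;\mathbb Q)$ that fixes $e_1,\dots,e_g$ and multiplies $e_{g+1},\dots,e_{2g},\omega$ by $u$. There is a graded ring isomorphism $\phi:H^*(M_d;\mathbb Q)\to H^*(M_{d'};\mathbb Q)$ with
$$(\sigma\otimes\phi)\big(\operatorname{ch}(E)\,e^{-(c_1+d\omega)/n}\big)=\operatorname{ch}(E')\,e^{-(c_1'+d'\omega)/n}. \tag{6.1}$$
This is [dCMSZ, Theorem 0.1], applied to the similitude $u^{-1}\sigma$. It is stated there over $\mathbb C$, but the isomorphism sends rational generators to rational generators.

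Suppose $d'\equiv ud\pmod{nR}$ with $u\in R^\times$, and take $\phi$ as in (f). Then
$$(\sigma\otimes\phi)\operatorname{ch}(E)=\operatorname{ch}(E')\,e^{r\omega+y},\qquad r=\frac{ud-d'}n\in R,\qquad y=\frac{\phi(c_1)-c_1'}n. \tag{6.2}$$

We first show that $y\in H^2(M_{d'};R)$. The middle Künneth components $\theta_j$ of $c_1(E)$ form a basis of $H^1(M_d;\mathbb Z)$, and (6.1) gives $\phi(\theta_j)\in R\theta_j'$.

Consider the class
$$\tilde\alpha=dc_1-n\int_C\operatorname{ch}_2(E).$$
The class $\int_C\operatorname{ch}_2(E)$ is integral, because $\int_Cc_1(E)^2$ is even. So $\tilde\alpha$ is integral and congruent to $dc_1$ modulo $n$. It restricts to $\alpha$ on $\check M_d$, and $\alpha$ generates $H^2(\check M_d;\mathbb Z)$ by (b) and Lemma 5.1. The spectral sequence of the fibration in (b) then shows that $H^2(M_d;\mathbb Z)$ is spanned by $\tilde\alpha$ and the products $\theta_i\theta_j$.

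Integrating the degree four part of (6.1) over $C$ gives $\phi(\tilde\alpha)=u^{-1}\tilde\alpha'$. So $\phi$ maps $H^2(M_d;R)$ into $H^2(M_{d'};R)$. Modulo $nH^2(M_{d'};R)$ we get
$$d\,\phi(c_1)\equiv\phi(\tilde\alpha)=u^{-1}\tilde\alpha'\equiv u^{-1}d'c_1'\equiv d\,c_1'.$$
As $d$ is invertible modulo $n$, this proves $y\in H^2(M_{d'};R)$.

Thus $r\omega+y$ is an $R$-linear combination of first Chern classes of topological line bundles. For $s\in R$ every binomial coefficient $\binom sk$ lies in $R$, and
$$e^{s\,c_1(L)}=\sum_k\binom sk\operatorname{ch}(L-1)^k .$$
So the class in (6.2) is the Chern character of an element of $K^0(C\times M_{d'})\otimes R$.

We have $\operatorname{ch}K^*(C)=H^*(C;\mathbb Z)$, and $\sigma$ is an automorphism of $H^*(C;R)$. Therefore $\phi$ sends the Chern character of each Künneth factor of $E$ to a sum
$$\sum_i r_i\operatorname{ch}(\xi_i),\qquad r_i\in R,\quad \xi_i\in K^*(M_{d'}).$$

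For an even factor, $\phi$ then sends the total Chern class to $\prod_i c(\xi_i)^{r_i}$. This lies in $H^*(M_{d'};R)$, again because the binomial coefficients lie in $R$. For an odd factor, $\phi$ sends each Chern class to an $R$-linear combination of Chern classes of the $\xi_i$.

By (e), $\phi$ maps $H^*(M_d;R)$ into $H^*(M_{d'};R)$. The same argument applies to $\phi^{-1}$, with $u^{-1}$ in place of $u$. This proves Theorem B. ∎
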